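\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Sharp range of blow up rates for energy critical NLS]{The sharp range of blow up rates for the $3$D energy-critical nonlinear Schr\"odinger equation}
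\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularly varying rates of radial one-bubble blow up for the focusing quintic NLS on $\R^3$. Let $W$ be the ground state. For a regularly varying pair of a scale $\lambda\to\infty$ and a phase $\alpha$, there is a radial solution such that
\[
u(t,x)-e^{i\alpha(T-t)}\lambda(T-t)^{\frac12}W(\lambda(T-t)x)
\]
converges in $\dot H^1$ as $t\to T^-$ if and only if $\int_0\lambda(s)^{-1}s^{-3/2}\,ds<\infty$. In particular $\lambda(s)=s^{-1/2-\nu}$ occurs for every $\nu>0$, where previously $\nu>1$ was required, and $\lambda(s)=s^{-1/2}|\log s|^{\mu}$ occurs with such a phase exactly when $\mu>1$. The solutions are built from a prescribed asymptotic profile, which may be large and which determines the rate by an explicit linear formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& Notation}

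This article concerns the speed at which solutions of
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu=-\Delta u-|u|^4u,\qquad (t,x)\in[0,T)\times\R^3,
\end{equation}
can concentrate a ground state in finite time. The conserved energy
\[
E(u)=\int\big[\tfrac12|\nabla u|^2-\tfrac16|u|^6\big]\,dx
\]
does not change under $v\mapsto v_\lambda=\lambda^{1/2}v(\lambda\,\cdot)$. The ground state $W(x)=(1+|x|^2/3)^{-1/2}$ satisfies $\Delta W+W^5=0$ and generates the stationary solutions $e^{i\alpha}W_\lambda$. We study radial solutions of the form
\begin{equation}\label{form}
u(t)=e^{i\alpha(T-t)}W_{\lambda(T-t)}+\eta(t),\qquad \lim_{t\to T^-}\|\eta(t)-\eta_*\|_{\dot H^1}=0,
\end{equation}
where $\lambda(s)\to\infty$ as $s\to0^+$. Such a solution is bounded in $\dot H^1$ and has no strong limit at time $T$, so it is a type II blow up solution. We call $\eta_*$ its \emph{asymptotic profile}.

The first solutions of this kind were found by Schmid \cite{S}, with $\lambda(s)=s^{-1/2-\nu}$ and $\alpha(s)=\alpha_0\log s$ for $\nu>1$ and $\alpha_0\in\R$. We give a necessary and sufficient condition for existence in the following larger class.

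\begin{Def}\label{def-rv}
A pair of continuous functions $\lambda>0$ and $\alpha\in\R$, defined for small $s>0$, is \emph{regularly varying} with indices $(\nu,\alpha_0)\in\R^2$ if
\[
\frac{\lambda(cs)}{\lambda(s)}\to c^{-\frac12-\nu},\qquad \alpha(cs)-\alpha(s)\to\alpha_0\log c\qquad\text{as }s\to0^+,
\]
locally uniformly in $c\in(0,\infty)$.
\end{Def}

We write $\Sigma=\{v\in H^1(\R^3): |x|v\in L^2\}$ and
\begin{equation}\label{cm}
m=\tfrac14+\tfrac\nu2+i\alpha_0,\qquad c_m=\pi^{-\frac12}\,4^m e^{-i\pi m/2}\,\Gamma(m+\tfrac12).
\end{equation}
Our main result is the following.

\begin{Th}\label{main}
Let $(\lambda,\alpha)$ be regularly varying, with $\lambda(s)\to\infty$ as $s\to0^+$. A radial solution of \eqref{NLS} of the form \eqref{form} exists for some $T>0$ and $\eta_*\in\dot H^1$ if and only if
\begin{equation}\label{crit}
\int_0\frac{ds}{\lambda(s)\,s^{3/2}}<\infty .
\end{equation}
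If \eqref{crit} holds and $\delta>0$, then for all small $T>0$ the solution can be chosen with $u\in C([0,T),\Sigma)$ and
\[
\sup_{t\in[0,T)}\|\eta(t)\|_{\dot H^1}\le\delta,\qquad |E(u)-E(W)|\le\delta,
\]
and with a compactly supported profile which is smooth away from the origin and satisfies
\[
\eta_*(r)=(1+o(1))\,\frac{\sqrt3\,e^{i\alpha(r^2)}}{c_m\,r\,\lambda(r^2)^{1/2}}\qquad\text{as }r=|x|\to0 .
\]
\end{Th}

\begin{Cor}\label{cor-powers}
Let $\lambda(s)=s^{-1/2-\nu}|\log s|^{\mu}$ and $\alpha(s)=\alpha_0\log s$, where $\nu>-\frac12$ and $\mu,\alpha_0\in\R$. A radial solution of the form \eqref{form} exists if and only if either $\nu>0$, or $\nu=0$ and $\mu>1$.
\end{Cor}

Each half of Theorem \ref{main} follows from a result in which regular variation plays no role. For existence we prescribe the profile. Given a radial, compactly supported $\eta_*\in H^1(\R^3)$, let
\begin{equation}\label{trace}
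A(s):=\Big(e^{-is\partial_r^2}\big[|r|\eta_*(|r|)\big]\Big)(0)=\frac{e^{i\pi/4}}{\sqrt{\pi s}}\int_0^\infty e^{-\frac{ir^2}{4s}}\eta_*(r)\,r\,dr,\qquad s>0.
\end{equation}
This is the value at the origin of an even free wave on the line.

\begin{Def}\label{def-adm}
A radial, compactly supported $\eta_*\in H^1(\R^3)\cap C^\infty(\R^3\setminus\{0\})$ is \emph{admissible} if there are $p\ge\frac12$ and a function $\omega:(0,\infty)\to(0,\infty)$ such that, with $p_\pm=p\pm\frac1{10}$, the following holds.
\begin{itemize}
\item[(A1)] We have $\omega(r)^2/r\to0$ as $r\to0$, and for all $r>0$, $c\ge1$, $k\ge0$,
\[
c^{p_-}\le\frac{\omega(cr)}{\omega(r)}\le c^{p_+},\qquad |\partial_r^k(r\eta_*)|\le C_k\,\omega(r)r^{-k}.
\]
\item[(A2)] For small $s>0$ we have $|A(s)|\gtrsim\omega(\sqrt s)$ and $s\partial_s\log|A(s)|^2\ge\frac14$.
\end{itemize}
\end{Def}

\begin{Th}\label{thm-profile}
If $\eta_*$ is admissible, then there are $T>0$ and a radial solution $u\in C([0,T),\Sigma)$ of \eqref{NLS} of the form \eqref{form} with asymptotic profile $\eta_*$ and
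\[
\lambda(s)=\frac{3}{|A(s)|^2},\qquad e^{i\alpha(s)}=\frac{A(s)}{|A(s)|}.
\]
\end{Th}

Lemma \ref{lem-regular} gives a simple test for admissibility. It covers smooth profiles that do not vanish at the origin. These correspond to $\nu=\frac12$.

\begin{Cor}\label{cor-smooth}
Every radial $\eta_*\in C_c^\infty(\R^3)$ with $\eta_*(0)\ne0$ is the asymptotic profile of a solution of the form \eqref{form}, with
\[
\lambda(s)=\frac{3\pi}{4|\eta_*(0)|^2\,s},\qquad \alpha(s)=\arg\eta_*(0)-\frac\pi4 .
\]
\end{Cor}

In the converse direction we prove the following bound.

\begin{Th}\label{thm-nec}
Let $u$ be a radial solution of the form \eqref{form}, where $\lambda,\alpha\in C^1$ and $\lambda(s)\to\infty$. If $s|\lambda'(s)|/\lambda(s)+s|\alpha'(s)|$ is bounded as $s\to0^+$, then \eqref{crit} holds.
\end{Th}

\begin{Rem}
(i) For pure powers with $\nu>1$, the convergence in \cite{S} takes place in $\dot H^1\cap\dot H^2$. We claim only $\dot H^1$ convergence. For pure powers our profile is a multiple of $r^{\nu-1/2+2i\alpha_0}$ near the origin. If $\nu\le1$, it does not belong to $\dot H^2$ unless $(\nu,\alpha_0)=(\frac12,0)$.

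(ii) The only spectral input is the coercivity lemma of Duyckaerts--Merle \cite{DM}. The argument in \cite{S} also needs the absence of embedded eigenvalues, which was checked numerically there and has since been proved by T.~Kim \cite{Kim2}.

(iii) We make no claim about non-radial solutions, or about the necessity of \eqref{crit} for parameters that oscillate faster than Theorem \ref{thm-nec} allows.
\end{Rem}

\subsection{Brief overview of earlier work}

\emph{Scattering and blow up}. For radial data, Kenig--Merle \cite{KM} described the dynamics below the energy $E(W)$, Duyckaerts--Merle \cite{DM} at this energy, and Nakanishi--Roy \cite{NR} slightly above it. Solutions that blow up on a sphere, with unbounded $\dot H^1$ norm, are due to Rapha\"el--Szeftel \cite{RS1}.

\emph{Type II solutions}. Ortoleva--Perelman \cite{OP} constructed global solutions of \eqref{NLS} with one bubble whose scale follows a power law. Global two-bubble solutions exist in dimensions $d\ge6$, see \cite{J3,JLX}. In finite time, besides the family of Schmid, there are the $H^\infty$ solutions of T.~Kim \cite{Kim1} with $\lambda(s)\sim s^{-2L}$ for integers $L\ge1$. In our notation these have $\nu=2L-\frac12$. To our knowledge no solution with $\nu\le1$ was known.

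\emph{Prescribed rates and prescribed profiles}. Continua of blow up rates go back to Krieger--Schlag--Tataru, see \cite{KST} for the quintic wave equation. For that equation Krieger--Schlag \cite{KS} reached the full range of powers, and Donninger--Huang--Krieger--Schlag \cite{DHKS} obtained rates which are not powers. The Schr\"odinger version of the method is due to Ortoleva--Perelman \cite{OP} and Perelman \cite{P}, and Li \cite{Li} recently applied it to energy supercritical equations. Constructions that start from the asymptotic profile appear in the work of Bourgain--Wang \cite{BW}, Jendrej \cite{J2}, Jendrej--Lawrie--Rodriguez \cite{JLR} and Kim--Kwon--Oh \cite{KKO}. For the wave equation, Jendrej \cite{J1} bounded the rate in terms of the profile. Theorem \ref{thm-nec} is in the same spirit.

\emph{The method in this article}. We use the division into three regions from \cite{OP,P,S}. Those works expand in powers of the ratio between the size of the bubble and the self-similar length. At $\nu=0$ this ratio may be only logarithmically small, so no finite expansion gains a power of $T-t$. We instead make a single interior correction and prove a stability estimate that loses no power of $T-t$.

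Several ingredients are classical. These are the compactness scheme of Merle \cite{M}, the shooting argument of C\^ote--Martel--Merle \cite{CMM}, and the mixed energy--virial functionals of Rapha\"el--Szeftel \cite{RS2} and Jendrej \cite{J2,J3}. Our functional interpolates between such an energy and the pseudoconformal energy, and it is damped up to $L^2$ terms. We control those terms by duality with the free flow on the line.

\subsection{Notation and Outline}

Section \ref{sec-approx} contains the approximate solution, and Section \ref{sec-exact} the proof of Theorem \ref{thm-profile}. In Section \ref{sec-nec} we prove Theorem \ref{thm-nec} and deduce Theorem \ref{main} and the corollaries.

\medskip\noindent\textbf{The approximate solution.}
From now on we replace $u(t)$ by $\overline{u(T-t)}$, so that the singularity is at $t=0^+$. We label the ground states by the coefficient of their tail. For $a\in\C\setminus\{0\}$ let
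\begin{equation}\label{Qa}
Q_a:=a\big(r^2+\tfrac13|a|^4\big)^{-\frac12}=e^{i\gamma}W_{1/\ell},\qquad a=\sqrt{3\ell}\,e^{i\gamma}.
\end{equation}
For $r\gg\ell$ the nonlinearity is weak, and $ru$ nearly solves the free equation in one variable. Since $rQ_a=a+O(r^{-2})$ has no term linear in $r$, the bubble acts as a Neumann condition at $r=0$, and $a$ is the boundary value. This explains \eqref{trace}. For pure powers the free wave is the leading self-similar term in \cite{OP,S}. We add one correction in $r\lesssim\sqrt t$ and a Taylor polynomial in $r\gtrsim\sqrt t$.

\medskip\noindent\textbf{Notation.}
All functions on $\R^3$ are radial. We identify $\C$ with $\R^2$ and put $v\cdot w=\operatorname{Re}(v\bar w)$ and $\la v,w\ra=\int v\cdot w\,dx$. Let $F(v)=\frac16|v|^6$. Then $F'(v)=|v|^4v$, and $F''$, $F'''$ denote the higher real derivatives. We fix a smooth even cut-off $0\le\chi\le1$ with $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. We set $y=r/\sqrt t$, and $\chi$ without an argument means $\chi(y)$. The relation $\sim$ means that $\lesssim$ holds in both directions. We often use the Sobolev, Hardy and radial Sobolev inequalities
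\begin{equation}\label{sob}
\|v\|_6+\|r^{-1}v\|_2+\|r^{\frac12}v\|_\infty\lesssim\|\nabla v\|_2 .
\end{equation}

\medskip\noindent\textbf{Local wellposedness.}
A solution on an interval $I$ is a function in $C(I,\dot H^1)\cap L^{10}_{loc}(I,L^{10})$ that satisfies Duhamel's formula. We use the following standard facts \cite{CW,KM,KT}. For each $B>0$ there is $\delta_0>0$ such that, if $t_0\in I$ and
\begin{equation}\label{lwp}
\|\nabla u_0\|_2\le B,\qquad \|e^{i(t-t_0)\Delta}u_0\|_{L^{10}(I\times\R^3)}\le\delta_0,
\end{equation}
then there is a unique solution on $I$ with $u(t_0)=u_0$, and $\|u\|_{L^{10}L^{10}}+\|\nabla u\|_{L^\infty L^2\cap L^2L^6}\le C(B)$. Solutions conserve the energy. On compact parts of their lifespan they depend continuously on the data in $\dot H^1$. Since $\|v\|_\infty^2\lesssim\|v\|_6\|\nabla v\|_6$, they belong to $L^4_{loc}L^\infty$. Hence $F'(u)\in L^1_{loc}\dot H^1$, and by Gronwall's lemma data in $\Sigma$ give solutions in $C(I,\Sigma)$.

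\section{Construction of approximate solutions from the asymptotic profile}\label{sec-approx}

Let $\eta_*$ be admissible. We put
\[
f=\overline{\eta_*},\qquad V_0(r)=|r|f(|r|)\in H^1(\R),\qquad V(t)=e^{it\partial_r^2}V_0,\qquad a(t)=V(t,0)=\overline{A(t)} .
\]
Let $Q=Q_{a(t)}$, and let $\ell(t),\gamma(t)$ be as in \eqref{Qa}. Further let
\[
b=\frac{\dot\ell}{\ell},\qquad \beta=\frac{\ell}{\sqrt t},\qquad \rho=r+\ell,\qquad \theta(r)=\frac{\omega(\min\{r,1\})^2}{r}.
\]
Then $|Q|\sim\ell^{1/2}/\rho$, the function $\theta$ is bounded, and $\theta(r)\to0$ as $r\to0$. In this section and the next, $t$ is small and constants may depend on $\eta_*$. By (A1) and (A2), we have $b\ge\frac1{4t}$ and
\begin{equation}\label{beta}
\beta(t)\sim\theta(\sqrt t)\to0,\qquad \theta(r)\lesssim\beta(t)\,y^{2p_+-1}\quad(y\ge1),\qquad \beta(s)\lesssim(t/s)^{\frac1{10}}\beta(t)\quad(s\le t).
\end{equation}
The function $\beta$ is the small parameter of the construction.

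\begin{Prop}[Approximation]\label{prop-approx}
There are $T_0>0$ and a radial function $U\in C^1((0,T_0]\times\R^3)\cap C((0,T_0],\Sigma)$ with the following properties.

(a) We have $U(t)-Q_{a(t)}\to f$ in $\dot H^1$ as $t\to0$, and
\begin{align}
|U-Q|+\rho|\partial_r(U-Q)|+t|\partial_t(U-Q)|&\lesssim\ell^{\frac12}\rho/t,&&r\le\sqrt t,\label{U-in}\\
|U|+(t/r)|\partial_rU|+(t/r)^2|\partial_tU|&\lesssim(\theta(r)/r)^{\frac12},&&r\ge\sqrt t.\label{U-out}
\end{align}

(b) The error $e=i\partial_tU+\Delta U+F'(U)$ satisfies
\begin{equation}\label{error}
\|\nabla e\|_2+t^{-1}\|(r+\sqrt t)e\|_2=o(\beta/t)\qquad\text{as }t\to0 .
\end{equation}
\end{Prop}

\subsection{Self-similar region $r\sim\sqrt t$: The free wave}
Fix an integer $N\ge3p$, and for $r>0$ let $V^N=\sum_{n=0}^N\frac{(it)^n}{n!}\partial_r^{2n}V_0$.

\begin{Lemma}\label{lem-free}
Assume (A1). For $0<t\le1$ and $j,k\ge0$ we have
\begin{align}
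|\partial_t^j\partial_r^kV|&\lesssim\omega(\sqrt t)\,t^{-j-\frac k2},&&0\le y\le2,\label{V-in}\\
|\partial_r^k(V-V^N)|&\lesssim\omega(\sqrt t)\,t^{-\frac k2}\,y^{k-1-p_-},&&y\ge1.\label{V-out}
\end{align}
\end{Lemma}

\begin{proof}
Since $\partial_tV=i\partial_r^2V$, we may take $j=0$. Fix $t$ and decompose $V_0=\sum_{l\in2^\Z}V_{0,l}$, where
\[
V_{0,l}=\big(\chi(y/l)-\chi(2y/l)\big)V_0=\omega(l\sqrt t)\,\varphi_l(y/l).
\]
By (A1), the $\varphi_l$ are bounded in every $C^k$, and they are supported in $\frac12\le|\cdot|\le2$.

For $l\le1$ the explicit kernel gives
\begin{equation}\label{small-l}
e^{it\partial_r^2}V_{0,l}=\omega(l\sqrt t)\,l\,e^{iy^2/4}\Phi_l(ly),\qquad \Phi_l(\xi)=\frac1{\sqrt{4\pi i}}\int e^{-i\xi s/2}e^{il^2s^2/4}\varphi_l(s)\,ds .
\end{equation}
For $l>1$, Taylor's formula for $e^{il^{-2}\partial^2}\varphi_l$ gives
\begin{equation}\label{large-l}
e^{it\partial_r^2}V_{0,l}-\sum_{n=0}^N\frac{(it)^n}{n!}\partial_r^{2n}V_{0,l}=\omega(l\sqrt t)\,l^{-2N-2}\,\Phi_l(y/l).
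\end{equation}
In both cases the $\Phi_l$ are bounded in the Schwartz class, uniformly in $l$ and $t$. We apply $\partial_y^k$, divide by $\omega(\sqrt t)$ and sum. For $y\ge0$ the result is bounded by a constant times
\[
(1+y)^k\sum_{l\le1}\frac{l^{1+p_-}}{(1+ly)^{2+p_-}}+\sum_{l>1}\frac{l^{p_+-2N-2}}{(1+y/l)^{1+p_-}}\lesssim(1+y)^{k-1-p_-}.
\]
Finally, the Taylor polynomial of $V_{0,l}$ is supported in $l/2\le|y|\le2l$. Thus those with $l>1$ in the region $y\le2$, and those with $l\le1$ in the region $y\ge1$, contribute only when $l\sim y\sim1$. They satisfy the claimed bounds.
\end{proof}

By \eqref{V-in} and (A2) we have $|\partial_t^ja|\lesssim|a|t^{-j}$, and hence
\begin{equation}\label{symbols}
|\partial_t^jb|+|\partial_t^j\dot\gamma|\lesssim t^{-1-j},\qquad j\ge0.
\end{equation}
The same decomposition gives the test for admissibility announced in the introduction.

\begin{Lemma}\label{lem-regular}
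Let $\eta_*\in H^1(\R^3)\cap C^\infty(\R^3\setminus\{0\})$ be any radial function of compact support. Suppose that for small $r>0$ we have $\eta_*\ne0$ and $|\partial_r^k\eta_*|\le C_kr^{-k}|\eta_*|$ for all $k$, and that $r\partial_r\eta_*/\eta_*\to2m-1$ as $r\to0$ for some $m\in\C$. Then $\eta_*$ is admissible, and
\[
A(s)=(c_m+o(1))\sqrt s\,\eta_*(\sqrt s)\qquad\text{as }s\to0 .
\]
\end{Lemma}

\begin{proof}
We have $rV_0'/V_0\to2\bar m$. Also $|V_0|^2/r=r|\eta_*|^2\to0$, by \eqref{sob} and density. Hence $p:=2\operatorname{Re}m\ge\frac12$. For small $r_1$, (A1) holds with $\omega=|V_0|$ on $(0,r_1]$ and $\omega(r)=\omega(r_1)(r/r_1)^p$ for $r\ge r_1$.

As $t\to0$, we have $V_0(\sqrt t\,y)/V_0(\sqrt t)\to|y|^{2\bar m}$ locally uniformly in $y\ne0$. By \eqref{small-l} and \eqref{large-l}, the piece $V_{0,l}$ contributes $O(\min\{l,l^{-1}\})$ to $a(t)/V_0(\sqrt t)$. Dominated convergence in $l$ gives
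\[
\frac{a(t)}{V_0(\sqrt t)}\to\frac1{\sqrt{4\pi i}}\lim_{R\to\infty}\int_\R e^{iy^2/4}|y|^{2\bar m}\chi(y/R)\,dy=\frac{(4i)^{\bar m}\,\Gamma(\bar m+\frac12)}{\sqrt\pi}=\overline{c_m}\ne0 .
\]
In particular $|a(t)|\sim\omega(\sqrt t)$ and $a(ts)/a(t)\to s^{\bar m}$. By \eqref{V-in} these quotients are bounded in $C^2([\frac12,2])$, so their first derivatives converge as well. Thus $t\dot a/a\to\bar m$, and (A2) follows.
\end{proof}

\subsection{Interior region $r\lesssim\sqrt t$}
Let $\Lambda=\frac12+x\cdot\nabla$ and $L_a=-\Delta-F''(Q_a)$. The operator $L=-\Delta-F''(W)$ acts as $L_+=-\Delta-5W^4$ on real parts and as $L_-=-\Delta-W^4$ on imaginary parts.

\begin{Lemma}\label{lem-inner}
There are smooth, real, radial solutions of $L_+\zeta_+=-W$ and $L_-\zeta_-=-\Lambda W$ such that, for $R\ge0$,
\[
\zeta_+(R)=\tfrac{\sqrt3}2R+S_+(R),\qquad \zeta_-(R)=-\tfrac{\sqrt3}4R+S_-(R),\qquad |\partial_R^kS_\pm|\lesssim(1+R)^{-k}.
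\]
\end{Lemma}

\begin{proof}
Let $w$ be the solution of $w''+5W^4w=RW$ with $w(0)=w'(0)=0$. It is odd, and we put $\zeta_+=w/R$. We integrate the equation twice and apply Gronwall's lemma to $|w|/(1+R)^2$. This gives $|w|\lesssim(1+R)^2$.

Now $\tilde w=w-\frac{\sqrt3}2R^2$ satisfies $\tilde w''=RW-\sqrt3-5W^4w=O((1+R)^{-2})$. Hence $\tilde w'$ is bounded. Differentiating the equation gives $\partial_R^k\tilde w=O((1+R)^{-k})$ for $k\ge2$. Since $\tilde w(0)=0$, the bounds on $S_+=\tilde w/R$ follow. The proof for $\zeta_-$ is the same, using $R\Lambda W=-\frac{\sqrt3}2+O(R^{-2})$.
\end{proof}

We define
\[
\zeta=e^{i\gamma}\ell^{\frac32}(\dot\gamma\zeta_++ib\zeta_-)(r/\ell),\qquad S=e^{i\gamma}\ell^{\frac32}(\dot\gamma S_++ibS_-)(r/\ell).
\]
We have $\partial_tQ=i\dot\gamma Q-b\Lambda Q$ and $\dot a=(\frac b2+i\dot\gamma)a$. Therefore, using \eqref{symbols},
\begin{equation}\label{zeta}
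L_a\zeta=i\partial_tQ,\qquad \zeta=-\tfrac i2\dot a\,r+S,\qquad |\partial_t^j\partial_r^kS|\lesssim\ell^{\frac32}t^{-1-j}\rho^{-k}.
\end{equation}
The growing part of $\zeta$ is already contained in $V/r$. Indeed, $V$ is even and $\partial_r^2V(t,0)=-i\dot a$. So for $r\le2\sqrt t$ and $k\le1$, \eqref{V-in} gives
\begin{equation}\label{Psi}
\Psi:=\frac{V-a}r+\frac i2\dot a\,r,\qquad |\partial_t^j\partial_r^k\Psi|\lesssim\ell^{\frac12}t^{-2-j}r^{3-k},\qquad (i\partial_t+\Delta)\Psi=-\tfrac12\ddot a\,r .
\end{equation}

\subsection{Remote region $\sqrt t\lesssim r$}
Here we solve \eqref{NLS} by a power series in $t$. Starting from $f_0=f$ and $P_0=0$, define for $r>0$
\[
i(n+1)f_{n+1}+\Delta f_n+G_n=0,\qquad i(n+1)P_{n+1}+\Delta P_n+G_n=0,
\]
where $G_n$ is the coefficient of $t^n$ in $F'(\sum_{k\le n}t^kf_k)$. All these functions vanish outside the support of $f$, and on that support $\omega(r)^2/r\sim\theta(r)$. As $\theta$ is bounded, induction gives
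\[
|\partial_r^kf_n|\lesssim\theta^{\frac12}r^{-\frac12-2n-k},\qquad |\partial_r^kP_n|+r^2|\partial_r^kG_n|\lesssim\theta^{\frac52}r^{-\frac12-2n-k}.
\]
Put
\[
P=\sum_{n=1}^Nt^nP_n,\qquad z^N=\sum_{n=0}^Nt^nf_n=\frac{V^N}r+P,\qquad e_1=(i\partial_t+\Delta)P+F'(z^N).
\]
Then $e_1$ is a polynomial in $t$ with no terms of degree less than $N$. Consequently, for $y\ge1$,
\begin{equation}\label{remote}
\begin{gathered}
|\partial_r^kz^N|\lesssim\theta^{\frac12}r^{-\frac12-k},\qquad |\partial_t^j\partial_r^kP|\lesssim\theta^{\frac52}r^{-\frac12-k}t^{-j}y^{-2},\\
|\partial_r^ke_1|\lesssim\theta^{\frac52}r^{-\frac52-k}y^{-2N}.
\end{gathered}
\end{equation}

\subsection{The final approximation}

\begin{proof}[Proof of Proposition \ref{prop-approx}]
We set
\[
U=\frac Vr+\chi\Big(Q-\frac ar+S\Big)+(1-\chi)P .
\]
For $r\le\sqrt t$ this reads $U=Q+\zeta+\Psi$, so \eqref{U-in} follows from \eqref{zeta} and \eqref{Psi}. For $1\le y\le2$, \eqref{zeta} and \eqref{remote} give
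\begin{equation}\label{transition}
|\partial_t^j\partial_r^k(U-V/r)|\lesssim\ell^{\frac32}t^{-1-j-\frac k2}.
\end{equation}
The bound \eqref{U-out} follows from \eqref{V-out}, \eqref{remote} and \eqref{transition}, because $\partial_tV=i\partial_r^2V$ and $\omega(\sqrt t)\le(r\theta(r))^{1/2}$ for $y\ge1$. Since $V\in C(\R,H^1(\R))$ and $rV\in C(\R,L^2(\R))$, the function $U$ has the stated regularity.

Next,
\[
U-Q-f=\frac{V-V_0-a}r+\chi S+(1-\chi)\Big(P-Q+\frac ar\Big).
\]
The numerator of the first term vanishes at $r=0$. Its $\dot H^1(\R^3)$ norm is therefore $\lesssim\|\partial_r(V-V_0)\|_{L^2(\R)}$, which tends to zero. The squared $\dot H^1$ norm of the remaining terms is $\lesssim\beta^3+\int_1^\infty\theta(\sqrt t\,y)^5y^{-5}dy$, which also tends to zero. This proves (a).

We turn to (b). For $r\le\sqrt t$, the equations in \eqref{zeta} and \eqref{Psi} give
\[
e=i\partial_tS+F''(Q)\Psi+\big[F'(U)-F'(Q)-F''(Q)(U-Q)\big].
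\]
The last two terms, and their images under $\rho\partial_r$, are $O(\ell^{5/2}\rho^{-1}t^{-2})$. For $1\le y\le2$ we write $e=(i\partial_t+\Delta)(U-V/r)+F'(U)$ and use \eqref{transition} and \eqref{U-out}. In both cases
\[
|e|+\rho|\partial_re|\lesssim\ell^{\frac32}t^{-2}.
\]
So the region $y\le2$ contributes $O(\beta^{3/2}/t)$ to \eqref{error}.

For $y\ge2$ we have $e=e_1+e_2$, where $e_2=F'(z^N+(V-V^N)/r)-F'(z^N)$. By \eqref{V-out} and \eqref{remote},
\[
|\nabla e_1|+\frac rt|e_1|\lesssim t^{-1}\theta^{\frac52}r^{-\frac32}y^{-2N},\qquad |\nabla e_2|+\frac rt|e_2|\lesssim\theta^2r^{-3}\,\omega(\sqrt t)\,t^{-\frac12}y^{-p_-}.
\]
By \eqref{beta} and $N\ge3p$, the squared $L^2$ norms of the right sides are bounded by constants times
\[
\frac1{t^2}\int_2^\infty\theta^5y^{-4N-1}dy\lesssim\frac{\beta^5}{t^2},\qquad
\frac\beta{t^2}\int_2^\infty\theta^4y^{-4-2p_-}dy\lesssim\frac{\beta^2}{t^2}\int_2^\infty\theta(\sqrt t\,y)^3y^{-4}dy .
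\]
The last integral tends to zero by dominated convergence.
\end{proof}

\section{Completion to exact solutions}\label{sec-exact}

We look for a solution $u=U+\eps$. Put
\[
\cF=F(U+\eps)-F(U)-F'(U)\cdot\eps,\qquad \cN=F'(U+\eps)-F'(U),\qquad \cR=\cN-F''(U)\eps .
\]
Then \eqref{NLS} becomes
\begin{equation}\label{eq-eps}
i\partial_t\eps+\Delta\eps+\cN+e=0 .
\end{equation}

\subsection{The linearized operator}
We quote the following from \cite[Lemmas 5.1 and 5.2]{DM}.

\begin{Lemma}[Duyckaerts--Merle]\label{lem-DM}
There are $\kappa>0$ and nonzero radial Schwartz functions $\cY_\pm$ with $iL\cY_\pm=\pm\kappa\cY_\pm$. Moreover $\la Lv,v\ra\gtrsim\|\nabla v\|_2^2$ for all radial $v\in\dot H^1$ such that
\[
\la\nabla\Lambda W,\nabla v\ra=\la i\nabla W,\nabla v\ra=\la L\cY_+,v\ra=\la L\cY_-,v\ra=0 .
\]
\end{Lemma}

The tangent plane to the family \eqref{Qa} is spanned by $\Lambda Q_a$ and $iQ_a$. It consists of the functions
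\[
Z_c:=\partial_sQ_{a+sc}\big|_{s=0}=\frac c{(r^2+3\ell^2)^{1/2}}-\frac{2|a|^2(a\cdot c)\,a}{3(r^2+3\ell^2)^{3/2}},\qquad c\in\C .
\]
From this formula we read off
\begin{equation}\label{Z}
\begin{gathered}
|Z_c|+\rho|\nabla Z_c|\lesssim\frac{|c|}\rho,\qquad \Big|Z_c-\frac cr\Big|\lesssim\frac{|c|\ell^2}{r\rho^2},\\
\|\nabla Z_c\|_2\lesssim\frac{|c|}{\sqrt\ell},\qquad \int_0^\infty|\partial_r(rZ_c)|\,dr\lesssim|c| .
\end{gathered}
\end{equation}
We write $\cB(v,w)=\la L_av,w\ra$ and $\cB(v)=\cB(v,v)$, and we define
\[
D(v)=\min_{c\in\C}\|\nabla(v-Z_c)\|_2,\qquad \Xi_\pm=e^{i\gamma}\ell^{-\frac52}(L\cY_\pm)(\cdot/\ell),\qquad \xi_\pm(v)=\la\Xi_\pm,v\ra .
\]
Note that $L_a(i\Xi_\pm)=\pm\kappa\ell^{-2}\Xi_\pm$.

\begin{Lemma}\label{lem-static}
For radial $v,w\in\dot H^1$ we have, with absolute constants and $c_0>0$,
\begin{gather}
|\cB(v,w)|\lesssim D(v)D(w),\qquad \cB(v)\ge c_0D(v)^2-C\big(\xi_+(v)^2+\xi_-(v)^2\big),\label{coer}\\
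\Big|\int F'''(Q)(v,v,w)\,dx\Big|\lesssim D(v)\,\|\nabla v\|_2\,\|\nabla w\|_2\qquad\text{if }w=v\text{ or }w=Z_c.\label{cubic}
\end{gather}
\end{Lemma}

\begin{proof}
By symmetry we may take $Q=W$. Differentiating $\Delta Q_{a+sc}+F'(Q_{a+sc})=0$ in $s$ gives $L_aZ_c=0$. Thus $\cB$ and $\xi_\pm$ do not change when some $Z_c$ is added to an argument. This gives the first bound in \eqref{coer}.

For the second bound we may assume that $v$ is $\dot H^1$-orthogonal to all $Z_c$. Within this orthogonal complement, choose a complement of $\ker\xi_+\cap\ker\xi_-$. It has dimension at most two. Hence $v=v_1+v_2$, where $v_1$ is as in Lemma \ref{lem-DM} and $\|\nabla v_2\|_2\lesssim|\xi_+(v)|+|\xi_-(v)|$. The bound follows.

A second differentiation gives $F'''(Q)(Z_c,Z_c,\cdot)=L_a\partial_s^2Q_{a+sc}|_{s=0}$, which is orthogonal to every $Z_{c'}$. By polarization, the trilinear form $\int F'''(Q)$ vanishes when all three arguments lie in the tangent plane. The form is bounded on $L^6$. Splitting $v$ into its tangential and orthogonal parts gives \eqref{cubic}.
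\end{proof}

\subsection{The gauge and the bootstrap}
Let $K''=\frac12\chi^2$ with $K(0)=K'(0)=0$. Thus $K(y)=y^2/4$ for $y\le1$, and $K$ is affine for $y\ge2$. We define
\[
\psi=\frac{r^2}{4t}+(tb-1)K(y),\qquad g=e^{-i\psi}\eps .
\]
A tilde on $U$, $\cN$, $\cR$ or $e$ also denotes multiplication by $e^{-i\psi}$. We have $\psi=br^2/4$ for $r\le\sqrt t$, and everywhere
\begin{equation}\label{psi}
2\partial_r^2\psi=b\chi^2+\frac{1-\chi^2}t,\qquad |\psi|+r|\nabla\psi|\lesssim y^2,\qquad t|\Delta\psi|+t^2|\Delta^2\psi|\lesssim1 .
\end{equation}
In $q:=\partial_t\psi+|\nabla\psi|^2$ the terms of quadratic growth cancel. Indeed
\begin{equation}\label{q}
q=\partial_t(tb)K+\frac{(tb-1)yK'}{2t}+\frac{(tb-1)^2(K')^2}t,\qquad\text{so}\qquad |\nabla q|\lesssim t^{-\frac32}\min\{y,1\}.
\end{equation}
Proposition \ref{prop-approx}(a) gives $|U|+|Q|\lesssim\rho^{-1/2}$ and $|U-Q|+|\tilde U-Q|\lesssim\rho^{-1/2}\min\{1,\rho^2/t\}$. Hence
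\begin{equation}\label{potentials}
|F''(U)-F''(Q)|\lesssim t^{-1},\qquad |F'''(U)-F'''(Q)|\lesssim\rho^{-\frac32}\min\{1,\rho^2/t\},
\end{equation}
and the same holds with $\tilde U$ in place of $U$.

We measure the remainder by
\[
Y=t^{-\frac12}\|\eps\|_2,\qquad Y_0=t^{-\frac12}\|\eps\|_{L^2(r\le2\sqrt t)},\qquad X=D(g)+Y,\qquad \xi_\pm=\xi_\pm(\eps).
\]
Because $Z_c$ decays slowly, the mass controls the tangential part of $g$.

\begin{Lemma}\label{lem-norm}
The function $v(y)=t^{1/4}\,y\,\eps(t,\sqrt t\,y)$ satisfies $Y_0^2=4\pi\|v\|_{L^2(0,2)}^2$, and
\[
\beta^{\frac12}\|\nabla g\|_2+\|\min\{y,1\}\nabla g\|_2+\|v\|_{W^{1,1}(0,2)}\lesssim X .
\]
\end{Lemma}

\begin{proof}
Write $g=Z_c+g^\perp$ with $\|\nabla g^\perp\|_2=D(g)$. By \eqref{Z} and H\"older's inequality,
\[
|c|\,t^{\frac14}\lesssim\|Z_c\|_{L^2(r\le\sqrt t)}\lesssim\|g\|_2+\sqrt t\,\|g^\perp\|_6\lesssim\sqrt t\,X .
\]
So $|c|\lesssim t^{1/4}X$, and the first two bounds follow from \eqref{Z}. By \eqref{Z}, Cauchy--Schwarz and Hardy's inequality, $\int_0^{2\sqrt t}|\partial_r(rg)|\,dr\lesssim t^{1/4}X$. Since $v=t^{-1/4}e^{i\psi}rg$ vanishes at $y=0$, the third bound follows from \eqref{psi}.
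\end{proof}

The functions $L\cY_\pm$ are linearly independent over $\R$. We may thus fix a radial Schwartz function $\Theta$ with $\la L\cY_+,\Theta\ra=1$ and $\la L\cY_-,\Theta\ra=0$. For $\sigma\in(0,1)$, $\vartheta\in[-1,1]$ and $t_0>0$, we consider the solution with data
\begin{equation}\label{data}
\eps(t_0)=\vartheta\,\sigma^{\frac32}\beta\,e^{i\gamma}\ell^{-\frac12}\Theta(\cdot/\ell)\big|_{t=t_0}.
\end{equation}
At $t=t_0$ we then have
\begin{equation}\label{data-bounds}
\xi_+=\vartheta\sigma^{\frac32}\beta,\qquad \xi_-=0,\qquad X+\|\nabla\eps\|_2\lesssim\sigma^{\frac32}\beta,\qquad Y\lesssim\beta^2 .
\end{equation}

\begin{Prop}[Bootstrap]\label{prop-boot}
There are $\sigma>0$ and $T>0$ with the following property. Let $0<t_0\le t_1\le T$, and suppose that the solution with data \eqref{data} exists on $[t_0,t_1]$ and satisfies there
\begin{equation}\label{boot}
X\le\sigma\beta,\qquad |\xi_\pm|\le\sigma^{\frac32}\beta .
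\end{equation}
Then the following holds on $[t_0,t_1]$.
\begin{itemize}
\item[(a)] $X\le\frac12\sigma\beta$.
\item[(b)] $\pm\frac d{dt}(\xi_\pm/\beta)^2>0$ whenever $|\xi_\pm|=\sigma^{3/2}\beta$.
\item[(c)] $\|\nabla\eps(t)\|_2=o(1)$.
\end{itemize}
\end{Prop}

Here and in the rest of this section, $o(1)$ stands for a quantity bounded by a nondecreasing function of $t$ that tends to zero as $t\to0$. This function and all constants are independent of $\sigma$, $\vartheta$, $t_0$ and $t_1$.

In the next two subsections we assume \eqref{boot}. Lemma \ref{lem-norm} and \eqref{sob} then give
\begin{equation}\label{eps-bounds}
\|\nabla g\|_2+\|\eps\|_6+\|r^{\frac12}\eps\|_\infty\lesssim\sigma\beta^{\frac12},\qquad \|\cR\|_{6/5}\lesssim\sigma^2\beta .
\end{equation}
Time integrals are handled with the following consequence of \eqref{beta}:
\begin{equation}\label{integrate}
t_0^{j+1}\beta(t_0)^k+\int_{t_0}^ts^j\beta(s)^k\,ds\lesssim t^{j+1}\beta(t)^k,\qquad j\ge-\tfrac12,\quad k=1,2 .
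\end{equation}

\subsection{The energy estimate}

\begin{Lemma}\label{lem-energy}
Let $Y_*(t)=\sup_{[t_0,t]}Y/\beta$. Then $X^2\lesssim\big(\sigma Y_*+\sigma^3+o(1)\big)\beta^2$.
\end{Lemma}

\begin{proof}
We denote quantities of the size of the right side by $O(\cE)$. Note that $Y^2\le XY=O(\cE)$ and $\xi_\pm^2=O(\cE)$. Consider
\[
\cG=\frac12\|\nabla g\|_2^2-\int\cF\,dx+\frac{\dot\gamma}2\|\eps\|_2^2 .
\]

\emph{Step 1: Expansion}. We claim that
\begin{equation}\label{expansion}
2\int\cF=\int F''(Q)g\cdot g+O(\cE),\qquad \int\cN\cdot\eps=\int F''(Q)g\cdot g+O(\cE).
\end{equation}
Both left sides are unchanged if $(U,\eps)$ is replaced by $(\tilde U,g)$. We expand them in powers of $g$. The terms of degree at least four are $O(\|g\|_6^4)=O(\sigma^4\beta^2)$. In the quadratic and cubic terms we replace $\tilde U$ by $Q$. By \eqref{potentials} and \eqref{sob}, this costs at most a constant times
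\[
\int\big(t^{-1}|g|^2+(\rho t)^{-\frac12}|g|^3\big)\lesssim Y^2+\int r^{-1}|g|^4\lesssim Y^2+\|\nabla g\|_2^4=O(\cE).
\]
By \eqref{cubic}, the remaining cubic term is $O(X\|\nabla g\|_2^2)=O(\sigma^3\beta^2)$. This proves \eqref{expansion}. In particular,
\begin{equation}\label{G-B}
\cG=\tfrac12\cB(g)+O(\cE).
\end{equation}

\emph{Step 2: The identity}. Let $\cD=\partial_t-i\dot\gamma+2\nabla\psi\cdot\nabla+\frac13\Delta\psi-i|\nabla\psi|^2$. We claim that $\frac d{dt}\cG=I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=-2\int\partial_r^2\psi\,|\nabla g|^2+\frac23\int\Delta\psi\;\cN\cdot\eps,&
I_2&=\frac12\int(\Delta^2\psi+\ddot\gamma)|\eps|^2-\la\nabla g,ig\nabla q\ra,\\
I_3&=-\la\cR,\cD U\ra,&
I_4&=\la\nabla g,i\nabla\tilde e\ra-\la\tilde\cN,i\tilde e\ra+\dot\gamma\la\eps,ie\ra .
\end{align*}
With $J=2\nabla\psi\cdot\nabla+\Delta\psi$, equation \eqref{eq-eps} reads
\[
\partial_tg=-Jg+i(\Delta g+\tilde\cN)-iqg+i\tilde e .
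\]
As a function of $(\tilde U,g)$, the density $\cF$ has partial gradients $\tilde\cR$ and $\tilde\cN$. Hence
\[
\frac d{dt}\Big(\frac12\|\nabla g\|_2^2-\int\cF\Big)=\la\Delta g+\tilde\cN,\,Jg+iqg-i\tilde e\ra-\la\tilde\cR,\partial_t\tilde U\ra .
\]
Homogeneity and phase invariance of $F$ give
\[
\cN\cdot\eps+\cR\cdot U=6\cF,\qquad \cN\cdot i\eps+\cR\cdot iU=0 .
\]
We also have $\nabla\cF=\tilde\cN\cdot\nabla g+\tilde\cR\cdot\nabla\tilde U$. Integrating by parts, we find
\begin{align*}
\la\Delta g,Jg+iqg\ra&=-2\int\partial_r^2\psi\,|\nabla g|^2+\frac12\int\Delta^2\psi\,|g|^2-\la\nabla g,ig\nabla q\ra,\\
\la\tilde\cN,Jg+iqg\ra&=\frac23\int\Delta\psi\;\cN\cdot\eps-\big\la\tilde\cR,(2\nabla\psi\cdot\nabla+\tfrac13\Delta\psi+iq)\tilde U\big\ra,\\
\frac12\frac d{dt}\|\eps\|_2^2&=\la\cR,iU\ra+\la\eps,ie\ra .
\end{align*}
The claim follows, because $e^{i\psi}(\partial_t+2\nabla\psi\cdot\nabla+iq)\tilde U=(\partial_t+2\nabla\psi\cdot\nabla-i|\nabla\psi|^2)U$.

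This computation is valid for any smooth, rapidly decaying $\eps$, if $e$ is defined by \eqref{eq-eps}. In our case $\eps(t_0)\in\Sigma$ and $\cN+e\in L^1([t_0,t_1],\Sigma)$. We approximate these by Schwartz functions and solve the inhomogeneous free equation. By the Strichartz estimates, the solutions converge to $\eps$ in $C\Sigma\cap L^4L^\infty$. The corresponding $\cN$ and $e$ then converge in $L^1\Sigma$, and the integrated identity passes to the limit.

\emph{Step 3: The terms $I_2$, $I_3$, $I_4$}. By \eqref{symbols}, \eqref{psi}, \eqref{q} and Lemma \ref{lem-norm}, we have $|I_2|\lesssim(Y^2+XY)/t$.

For $r\le\sqrt t$ we have $\cD=\partial_t-i\dot\gamma+b\Lambda-i|\nabla\psi|^2$, so that $\cD Q=-i|\nabla\psi|^2Q$. This cancellation is the reason for the choice of $\psi$ near the origin. With \eqref{U-in} and \eqref{U-out}, it gives $|\cD U|\lesssim\rho^{3/2}t^{-2}$ on all of $\R^3$. Further $|\cR|\lesssim(\rho^{-3/2}+|\eps|^3)|\eps|^2$, and $\rho^{3/2}|\eps|^3\lesssim1$ for $r\ge\ell$. Therefore
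\[
|I_3|\lesssim t^{-2}\|\eps\|_2^2+t^{-2}\ell^{\frac32}\int_{r\le\ell}|\eps|^5\lesssim t^{-1}\big(Y^2+\beta^2\|\eps\|_6^5\big).
\]
Finally,
\[
I_4=\cB(g,i\tilde e)-\big\la(F''(\tilde U)-F''(Q))g+\tilde\cR,\,i\tilde e\big\ra+\dot\gamma\la\eps,ie\ra .
\]
By \eqref{coer}, \eqref{potentials}, \eqref{eps-bounds} and \eqref{error},
\[
|I_4|\lesssim(X+\sigma^2\beta)\big(\|\nabla\tilde e\|_2+t^{-\frac12}\|e\|_2\big)=o(\beta^2/t).
\]
Altogether $I_2+I_3+I_4=O(\cE/t)$.

\emph{Step 4: The term $I_1$}. We have $\frac23\Delta\psi=b$ for $r\le\sqrt t$, and $|U|^4+|Q|^4+|\eps|^4\lesssim t^{-1}$ for $r\ge\sqrt t$. By \eqref{expansion},
\[
\frac23\int\Delta\psi\;\cN\cdot\eps=b\int F''(Q)g\cdot g+O(\cE/t).
\]
Next, $2\partial_r^2\psi\ge\frac1{4t}+(b-\frac1{4t})\chi^2$ by \eqref{psi}. Since $\int|\nabla(\chi g)|^2=\int\chi^2|\nabla g|^2-\int\chi\Delta\chi\,|g|^2$, we also have
\[
\int\chi^2|\nabla g|^2-\int F''(Q)g\cdot g=\cB(\chi g)+O(Y^2).
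\]
It follows that
\[
I_1\le-\frac1{4t}\cB(g)-\Big(b-\frac1{4t}\Big)\cB(\chi g)+O(\cE/t).
\]
Now $|e^{-i\psi}-1|+|\chi e^{-i\psi}-1|\lesssim y^2=\beta^2(r/\ell)^2$, and $L\cY_\pm$ are Schwartz functions. Thus $\xi_\pm(g)$ and $\xi_\pm(\chi g)$ differ from $\xi_\pm$ by $O(\beta^2\|\eps\|_6)$. By \eqref{coer},
\begin{equation}\label{coer2}
\cB(\chi g)\ge-O(\cE),\qquad \cB(g)\ge c_0D(g)^2-O(\cE).
\end{equation}
Recall that $0\le b-\frac1{4t}\lesssim t^{-1}$. With \eqref{G-B} and Step 3, we arrive at
\[
\frac d{dt}\cG\le-\frac1{2t}\cG+O(\cE/t),\qquad\text{that is,}\qquad \frac d{dt}\big(t^{\frac12}\cG\big)\le O(t^{-\frac12}\cE).
\]
We have $\cG(t_0)=O(\cE(t_0))$ by \eqref{data-bounds} and \eqref{G-B}. Hence \eqref{integrate} gives $\cG\le O(\cE)$. The lemma now follows from \eqref{G-B} and \eqref{coer2}.
\end{proof}

\subsection{The mass estimate}
It remains to show that $Y$ is much smaller than $\sigma\beta$. We test $\eps$ against approximate solutions of the linearized equation, built from even free waves.

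\begin{Lemma}\label{lem-dual}
Let $v$ be as in Lemma \ref{lem-norm}. For each $\varphi_0\in C_c^\infty((0,2),\C)$,
\[
\Big|\int_0^2iv\cdot\varphi_0\,dy\Big|\le C_{\varphi_0}\big(\sigma^2+o(1)\big)\beta .
\]
\end{Lemma}

\begin{proof}
Fix $t$ and extend $\varphi_0$ evenly. For $s\in[t_0,t]$ let
\[
\varphi(s,r)=\big(e^{i(s/t-1)\partial_y^2}\varphi_0\big)(r/\sqrt t),\qquad c(s)=\varphi(s,0),\qquad \Phi=Z_c+\frac{\varphi-c}r .
\]
Unless indicated, all quantities in this proof are evaluated at time $s$. The function $\varphi$ is even and solves $i\partial_s\varphi+\partial_r^2\varphi=0$. Moreover
\[
|c|+t|\dot c|\lesssim1,\qquad |\varphi-c|\lesssim\min\{1,r^2/t\}.
\]
Since $c(t)=0$, we have $\la i\eps(t),\Phi(t)\ra=4\pi t^{3/4}\int_0^2iv\cdot\varphi_0\,dy$. Also $\Phi\in H^1$ by \eqref{Z}. Equation \eqref{eq-eps} gives
\begin{equation}\label{duality}
\frac d{ds}\la i\eps,\Phi\ra=-\la\eps,\Omega\ra-\la e,\Phi\ra-\la\cR,\Phi\ra,\qquad \Omega=i\partial_s\Phi+\Delta\Phi+F''(U)\Phi .
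\end{equation}

\emph{Linear terms}. Using $L_aZ_c=0$, we compute
\[
\Omega=i\partial_s\Big(Z_c-\frac cr\Big)+\big(F''(U)-F''(Q)\big)Z_c+F''(U)\frac{\varphi-c}r .
\]
By the formula for $Z_c$, the first term is $O(\ell^2/(sr\rho^2))$. For $r\le\sqrt s$ the other two terms obey the same bound, by \eqref{U-in}. For $r\ge\sqrt s$ they are $O(\theta^2r^{-3})$, by \eqref{U-out}. Thus
\[
\|\Omega\|_2^2\lesssim s^{-\frac32}\Big(\beta+\int_1^\infty\theta(\sqrt s\,y)^4y^{-4}dy\Big)=o(s^{-\frac32}),
\]
and $\la\eps,\Omega\ra=o(\beta s^{-1/4})$. Since $|\Phi|\lesssim r^{-1}$, \eqref{error} gives
\[
|\la e,\Phi\ra|\lesssim\|(r+\sqrt s)e\|_2\,\|r^{-1}(r+\sqrt s)^{-1}\|_2=o(\beta s^{-\frac14}).
\]

\emph{Nonlinear term}. We have $\|\Phi-Z_c\|_6\lesssim t^{-1/4}\le s^{-1/4}$. So $\la\cR,\Phi-Z_c\ra=O(\sigma^2\beta s^{-1/4})$ by \eqref{eps-bounds}. By \eqref{potentials} and $|\eps-g|\lesssim\min\{1,r^2/s\}|\eps|$,
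\[
\big|\cR\cdot Z_c-\tfrac12F'''(Q)(g,g,Z_c)\big|\lesssim\rho^{-\frac52}\min\{1,\rho^2/s\}|\eps|^2+(|U|^2+|\eps|^2)|\eps|^3|Z_c| .
\]
The weight in front of $|\eps|^2$ has $L^{3/2}$ norm $O(s^{-1/4})$, and $\|\nabla Z_c\|_2\lesssim\beta^{-1/2}s^{-1/4}$. With \eqref{cubic} and \eqref{eps-bounds} we obtain
\[
|\la\cR,Z_c\ra|\lesssim s^{-\frac14}\Big(\|\eps\|_6^2+\beta^{-\frac12}\|\eps\|_6^3+\beta^{-\frac12}X\|\nabla g\|_2\Big)\lesssim\sigma^2\beta s^{-\frac14}.
\]

At $s=t_0$, \eqref{data} gives $|\la i\eps,\Phi\ra|\lesssim\beta\ell^{3/2}=\beta^{5/2}t_0^{3/4}$. We conclude by integrating \eqref{duality} and using \eqref{integrate}.
\end{proof}

\begin{Lemma}\label{lem-mass}
For each $\delta>0$ we have $Y^2\le\big(C\delta\sigma^2+C_\delta(\sigma^3+o(1))\big)\beta^2$, where $C$ does not depend on $\delta$.
\end{Lemma}

\begin{proof}
The unit ball of $W^{1,1}(0,2)$ is precompact in $L^2(0,2)$. Hence there are finitely many $\varphi_j\in C_c^\infty((0,2),\C)$, depending only on $\delta$, such that
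\[
\|w\|_{L^2(0,2)}\le\delta\|w\|_{W^{1,1}(0,2)}+\max_j\Big|\int_0^2iw\cdot\varphi_j\,dy\Big|\qquad\text{for all }w\in W^{1,1}(0,2).
\]
By Lemmas \ref{lem-norm} and \ref{lem-dual},
\begin{equation}\label{Y0}
Y_0\le\big(C\delta\sigma+C_\delta(\sigma^2+o(1))\big)\beta .
\end{equation}
The exterior mass $M=\int(1-\chi)|\eps|^2$ satisfies
\[
\frac d{dt}M=-\int\partial_t\chi\,|\eps|^2+2\la\eps\nabla\chi,i\nabla\eps\ra+2\la(1-\chi)\eps,i\cN+ie\ra .
\]
For $1\le y\le2$ we have $|\nabla\eps|\lesssim|\nabla g|+t^{-1/2}|\eps|$. So the first two terms are $O(XY_0)$ by Lemma \ref{lem-norm}. For $y\ge1$, \eqref{U-out} and \eqref{eps-bounds} give
\[
t\big(|U|^4+|\eps|^4\big)\lesssim\sup_{y\ge1}\theta(\sqrt t\,y)^2y^{-2}+\beta^2=o(1).
\]
With \eqref{error}, the last term is therefore $o(\beta^2)$. We now integrate, using \eqref{Y0}, \eqref{data-bounds} and \eqref{integrate}. This bounds $M/t$ as required. Finally, $Y^2\le M/t+XY_0$.
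\end{proof}

\subsection{Closing the argument}

\begin{proof}[Proof of Proposition \ref{prop-boot}]
By Lemmas \ref{lem-energy} and \ref{lem-mass},
\[
\frac{X^2}{\beta^2}\lesssim\sigma\big(\delta\sigma^2+C_\delta(\sigma^3+o(1))\big)^{\frac12}+\sigma^3+o(1).
\]
We obtain (a) by choosing first $\delta$, then $\sigma$, and then $T$ small.

For (b), write \eqref{eq-eps} as $\partial_t\eps=-iL_a\eps+i(F''(U)-F''(Q))\eps+i\cR+ie$. We pair this with $\Xi_\pm$ and use $\|\Xi_\pm\|_{6/5}+t\|\partial_t\Xi_\pm\|_{6/5}+\ell^2\|\Xi_\pm\|_6\lesssim1$. Since $\ell^2=\beta^2t$, we find
\[
|\ell^2\dot\xi_\pm\mp\kappa\xi_\pm|\lesssim\beta^2\|\eps\|_6+\|\cR\|_{6/5}+\beta^2t\|e\|_6\lesssim(\sigma^2+o(1))\beta .
\]
As $\ell^2|\dot\beta|/\beta\lesssim\beta^2$, it follows that
\[
\ell^2\frac d{dt}\frac{\xi_\pm}\beta=\pm\kappa\frac{\xi_\pm}\beta+O(\sigma^2)+o(1).
\]
This gives (b), if $\sigma$ and then $T$ are small.

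For (c), recall that $U-Q\to f$ in $\dot H^1$ while $Q$ concentrates. Hence $E(U(t))\to E(W)+E(f)$. Conservation of energy and \eqref{data-bounds} give $E(u)-E(U(t))=o(1)$. As $\|\eps\|_6=o(1)$, this means
\[
\tfrac12\|\nabla\eps\|_2^2+\la\nabla U,\nabla\eps\ra=o(1).
\]
Let $f^t=e^{t\Delta}f$. Then $f^t\to f$ in $\dot H^1$ and $\|\Delta f^t\|_2\lesssim t^{-1/2}$. Therefore
\[
\la\nabla U,\nabla\eps\ra=\la F'(Q),\eps\ra-\la\Delta f^t,\eps\ra+\la\nabla(U-Q-f^t),\nabla\eps\ra=o(1)\big(1+\|\nabla\eps\|_2\big),
\]
and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-profile}]
Take $\sigma$ and $T$ from Proposition \ref{prop-boot}, with $\sigma$ so small that \eqref{data-bounds} implies \eqref{boot} at $t_0$.

\emph{Step 1: Continuation}. The functions $U(t)$ are bounded in $\dot H^1$, and for each $\tau>0$ the set $U([\tau,T])$ is compact in $\dot H^1$. We decrease $T$ so that the bound in (c) is small compared with $\delta_0$ in \eqref{lwp}. As long as \eqref{boot} holds, the data $u(t)$ with $t\in[\tau,T]$ then satisfy \eqref{lwp} on intervals whose length depends only on $\tau$. So the solution can be continued. Its $L^{10}L^{10}$ and $L^4L^\infty$ norms for $t\ge\tau$ are bounded independently of $t_0$ and $\vartheta$.

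\emph{Step 2: Shooting}. Fix $t_0\in(0,T)$. Let $[t_0,t_1(\vartheta)]\subset[t_0,T]$ be the maximal interval on which \eqref{boot} holds. Suppose that $t_1(\vartheta)<T$ for all $\vartheta\in[-1,1]$. By (a), and by (b) for $\xi_-$, we then have $|\xi_+|=\sigma^{3/2}\beta$ at $t_1(\vartheta)$. The sign of $\xi_+$ at that time splits $[-1,1]$ into disjoint sets $\mathcal I_+$ and $\mathcal I_-$. By (b), $\pm1\in\mathcal I_\pm$.

Let $\vartheta\in\mathcal I_+$. By (b), there is $t'\in(t_1(\vartheta),T)$ such that $\xi_+>\sigma^{3/2}\beta$ at $t'$ and $\xi_+>-\sigma^{3/2}\beta$ on $[t_0,t']$. By continuous dependence, both conditions persist for nearby parameters, and they force these parameters to lie in $\mathcal I_+$. So $\mathcal I_+$ is open, and likewise $\mathcal I_-$. This contradicts the connectedness of $[-1,1]$. Hence \eqref{boot} holds on $[t_0,T]$ for some $\vartheta$.

\emph{Step 3: The limit}. Let $u_n$ be the solutions so obtained for a sequence of initial times tending to zero. We have $\nabla\psi=\frac x{2t}+O(t^{-1/2})$ and $|\nabla\psi||\eps|\le|\nabla\eps|+|\nabla g|$. Thus on each $[\tau,T]$ the $u_n$ are bounded in $L^\infty\Sigma$, and their time derivatives are bounded in $L^\infty H^{-1}$. The embedding $\Sigma\subset L^2\cap L^5$ is compact. So a subsequence converges in $C([\tau,T],L^2\cap L^5)$ for every $\tau>0$.

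The limit $u$ solves \eqref{NLS} in distributions. By Step 1 it lies in $L^\infty\Sigma\cap L^{10}L^{10}\cap L^4L^\infty$ on each $[\tau,T]$. Therefore $F'(u)\in L^1_{loc}\Sigma$, and $u\in C((0,T],\Sigma)$ is a solution. By (c) and weak lower semicontinuity, $\|\nabla(u-U)(t)\|_2\to0$ as $t\to0$. Hence $u(t)-Q_{a(t)}\to f$ in $\dot H^1$, and $\overline{u(T-t)}$ is the required solution.
\end{proof}

\section{Necessity of the integral condition}\label{sec-nec}

\subsection{The mass transferred to the bubble}
A bubble with tail coefficient $a(t)$ needs a mass of order $|a(t)|^2\sqrt t$. We show that this mass has to be supplied by the regular part of the solution, and that finite energy limits the supply.

\begin{proof}[Proof of Theorem \ref{thm-nec}]
After time reversal, $u$ is a radial solution on $(0,T]$ with $u(t)-Q_{a(t)}\to f$ in $\dot H^1$. Here $a=\sqrt{3/\lambda}\,e^{-i\alpha}$ tends to zero, and $t|\dot a|\lesssim|a|$. We keep the notation $Q$, $\ell$, $\gamma$ of \eqref{Qa}. We must show that $\int_0|a|^2t^{-3/2}dt<\infty$, and we may decrease $T$ freely.

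Let $z$ be the solution on $[0,T]$ with $z(0)=f$, and put
\[
w=u-z=Q+h,\qquad \cN=F'(u)-F'(z).
\]
Then $\|\nabla h(t)\|_2\to0$ and $w(t)\rightharpoonup0$ in $\dot H^1$ as $t\to0$. Hence
\[
w(t)=i\int_0^te^{i(t-s)\Delta}\cN(s)\,ds .
\]
Since $\cN$ is bounded in $L^{6/5}\subset\dot H^{-1}$, we get $\|w\|_2^2\le\|w\|_{\dot H^{-1}}\|w\|_{\dot H^1}\lesssim t$. On the other hand $\|w\|_{L^2(r\le\ell)}\gtrsim\ell$, and so $\ell\lesssim\sqrt t$. Define
\[
a_*(t)=\sup_{s\le t}|a(s)|,\qquad M(t)=t^{-\frac14}\sup_{s\le t}\|w(s)\|_2\lesssim1,\qquad H(t)=t^{\frac16}\|z\|_{L^3((0,t),L^\infty)} .
\]

\emph{Step 1: A weighted estimate}. On $(0,t)\times\R^3$ we have
\begin{equation}\label{kato}
\|r^{-\frac58}w\|_{L^2L^2}\lesssim\|r^{\frac{11}8}\cN\|_{L^2L^2}.
\end{equation}
We follow Kato's argument \cite{Kato}. Extend $\cN$ by zero, multiply its Duhamel integral by $e^{-\delta s}$, and take the Fourier transform in time. This produces resolvents of $-\Delta$, whose kernels are bounded by $(4\pi|x-x'|)^{-1}$. The Stein--Weiss inequality \cite{SW} gives $\||x|^{-5/8}(|\cdot|^{-1}*G)\|_2\lesssim\||x|^{11/8}G\|_2$ on $\R^3$. Plancherel's theorem and the limit $\delta\to0$ yield \eqref{kato}.

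By \eqref{sob},
\[
r^{\frac{11}8}|\cN|\lesssim r^2\big(|z|^4+|h|^4\big)\,r^{-\frac58}|w|+r^{\frac78}|Q|^4,\qquad \|r^{\frac78}|Q|^4\|_2\sim\|r^{-\frac58}Q\|_2\sim|a|^{\frac34}.
\]
The factor $r^2|h|^4$ is uniformly small. The factor $r^2|z|^4$ is bounded. It is small for $r\le r_0$ if $r_0$ is small, because $z([0,T])$ is compact in $\dot H^1$. The left side of \eqref{kato} is finite, since $w\in L^\infty H^1$. We absorb the small terms and bound the region $r\ge r_0$ by the mass of $w$. This gives
\[
\|r^{-\frac58}w\|_{L^2L^2}+\|r^{-\frac58}h\|_{L^2L^2}\lesssim\sqrt t\,(a_*+M)^{\frac34}.
\]
For radial $v$, H\"older's inequality and \eqref{sob} give
\[
\int|v|^5\le\Big(\int r^{-\frac54}|v|^2\Big)^{\frac23}\Big(\int r^{\frac52}|v|^{11}\Big)^{\frac13}\lesssim\|r^{-\frac58}v\|_2^{\frac43}\|\nabla v\|_2^{\frac{11}3}.
\]
Consequently
\begin{equation}\label{L5}
\big\|\,\|w\|_5^5\big\|_{L^{3/2}(0,t)}\lesssim t^{\frac23}(a_*+M),\qquad \big\|\,\|h\|_5^5\big\|_{L^{3/2}(0,t)}=o(1)\,t^{\frac23}(a_*+M).
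\end{equation}

\emph{Step 2: Upper bound for the mass}. We have
\begin{equation}\label{cross}
|\cN-F'(w)|\lesssim|z|^4|w|+|z||w|^4 .
\end{equation}
Since $iF'(w)\cdot w=0$, it follows that
\[
\frac d{dt}\|w\|_2^2=2\la i\cN,w\ra\lesssim\|z\|_\infty^4\|w\|_2^2+\|z\|_\infty\|w\|_5^5 .
\]
Recall that $z\in L^4L^\infty$. Gronwall's lemma and \eqref{L5} give $M^2\lesssim H(a_*+M)$. Thus
\begin{equation}\label{M-upper}
M\lesssim\sqrt{Ha_*}+H .
\end{equation}

\emph{Step 3: Lower bound for the mass}. Fix a nonzero function $\phi\in C_c^\infty((\frac12,1))$ with $\phi\ge0$, and let $\Phi(s,x)=\phi(s/t)e^{i\gamma(s)}\chi(r/\sqrt t)$. As $s|\dot\gamma(s)|\lesssim1$, the equation for $w$ gives
\[
\Big|\int\la\cN,\Phi\ra\,ds\Big|=\Big|\int\la w,i\partial_s\Phi+\Delta\Phi\ra\,ds\Big|\lesssim tM .
\]
Since $\ell\lesssim\sqrt t$ and $|a(s)|\sim|a(t)|$ on $[t/2,t]$, we have $\int\la F'(Q),\Phi\ra\,ds\gtrsim t|a(t)|$. By \eqref{cross}, for $\delta\in(0,1)$,
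\[
|\cN-F'(Q)|\lesssim\delta^{-3}|z|^4|w|+\delta|w|^5+|h||Q|^4+|h|^5 .
\]
We integrate this over the support of $\Phi$. The first term contributes $O(\delta^{-3}tM)$, because $z\in L^4L^\infty$. The third contributes $o(ta_*)$, because $\||Q|^4\|_{6/5}\sim|a|$. The other two are bounded by \eqref{L5}. Therefore
\[
|a(t)|\lesssim(\delta+o(1))\,a_*(t)+\delta^{-3}M(t).
\]
We fix $\delta$ small and use \eqref{M-upper}. For small $t$ this gives $|a(t)|\le\frac12a_*(t)+CH(t)$. Both $a_*$ and $H$ are nondecreasing, so $a_*\lesssim H$.

\emph{Step 4: Summation}. It remains to show that
\[
\|z\|_*^2:=\int_0^TH(t)^2t^{-\frac32}\,dt=\int_0^T\Big(t^{-\frac1{12}}\|z\|_{L^3((0,t),L^\infty)}\Big)^2\frac{dt}t
\]
is finite. Let $v\in\dot H^1$, and let $v^{(n)}$ be its Littlewood--Paley piece at frequency $n\in2^\Z$. By Bernstein's inequality, the conservation of mass, and the Strichartz estimate in $L^3L^{18/5}$,
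\[
t^{-\frac1{12}}\|e^{is\Delta}v^{(n)}\|_{L^3((0,t),L^\infty)}\lesssim\min\big\{(n\sqrt t)^{\frac12},(n\sqrt t)^{-\frac16}\big\}\,\|\nabla v^{(n)}\|_2 .
\]
Schur's test gives $\|e^{is\Delta}v\|_*\lesssim\|\nabla v\|_2$. The norm $\|\cdot\|_*$ does not increase under multiplication by the indicator of a time interval. Duhamel's formula and Minkowski's inequality thus yield $\|z\|_*\lesssim\|\nabla f\|_2+\|F'(z)\|_{L^1\dot H^1}<\infty$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
We first smooth the parameters. With $m$ as in \eqref{cm}, put
\[
k(\tau)=\tfrac12\log\big(3/\lambda(e^\tau)\big)+i\alpha(e^\tau)-m\tau .
\]
By Definition \ref{def-rv}, $k(\tau+\tau')-k(\tau)\to0$ as $\tau\to-\infty$, locally uniformly in $\tau'$. Let $k_1$ be the convolution of $k$ with a smooth, compactly supported function of integral one. Then $k_1-k$ and all derivatives of $k_1$ tend to zero as $\tau\to-\infty$. So $A_1(s)=s^me^{k_1(\log s)}$ satisfies, as $s\to0$,
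\[
\frac{A_1}{\sqrt{3/\lambda}\,e^{i\alpha}}\to1,\qquad \frac{sA_1'}{A_1}\to m,\qquad |\partial_s^jA_1|\lesssim s^{-j}|A_1| .
\]
We have $\|Q_a-Q_{a'}\|_{\dot H^1}\to0$ whenever $a/a'\to1$. Hence \eqref{form} is equivalent to $u(t)-Q_{A_1(T-t)}\to\eta_*$. The necessity of \eqref{crit} now follows from Theorem \ref{thm-nec}.

Conversely, assume \eqref{crit}. This forces $\nu\ge0$, so $c_m$ is finite and nonzero. For small $r_0>0$ let
\[
\eta_*(r)=\chi(r/r_0)\,\frac{A_1(r^2)}{c_m\,r},\qquad\text{so that}\qquad \|\nabla\eta_*\|_2^2\lesssim\int_0^{4r_0^2}\frac{ds}{\lambda(s)s^{3/2}} .
\]
Thus $\eta_*\in H^1$, and its norm tends to zero with $r_0$. By Lemma \ref{lem-regular}, $\eta_*$ is admissible and $A/A_1\to1$. Theorem \ref{thm-profile} provides a solution of the form \eqref{form}. Its energy is $E(W)+E(\eta_*)$. To obtain the bounds by $\delta$, we take $r_0$ small, restrict the solution to a short interval before the blow up time, and translate in time.
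\end{proof}

Corollary \ref{cor-powers} is a special case of Theorem \ref{main}. For Corollary \ref{cor-smooth}, Lemma \ref{lem-regular} applies with $m=\frac12$ and gives
\[
A(s)=(2+o(1))\,e^{-i\pi/4}\sqrt{s/\pi}\;\eta_*(0).
\]
The claim then follows from Theorem \ref{thm-profile}.

\end{document}
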